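\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,url}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\YY}{\mathcal{Y}}

\begin{document}
\title[Large balls of torsion and prescribed entropy]
{Infinite groups with large balls of torsion elements and prescribed entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Grigorchuk group; balls of torsion; growth rates; polycyclic groups}
\subjclass[2020]{Primary 20F69; Secondary 20F50, 20F16}
\begin{abstract}
The growth rate of a polycyclic group generated by three involutions can be
prescribed to any accuracy, anywhere in the possible range $[1,2]$, even if an
arbitrarily large ball is required to consist of torsion elements. In the limit,
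every number in $[1,2)$ is the growth rate of an amenable, residually finite
torsion group. We also prove that the algebraic entropies of linear groups are
dense in the positive reals. The examples are subdirect products of many groups
of small entropy.
\end{abstract}
\maketitle

A finitely generated solvable torsion group is finite. Bartholdi and de
Cornulier~\cite{BC} showed that no ball of fixed radius suffices for this
conclusion: for every $n$, there are infinite solvable groups generated by three
involutions whose $n$-ball consists of torsion elements. Their groups can be
taken virtually abelian, polycyclic of exponential growth, or non-polycyclic.
They approximate the first Grigorchuk group, so they grow more and more slowly as
$n$ increases. We ask which rates of growth are compatible with a large ball of
torsion elements.

If $G$ is generated by a finite symmetric set $S$, with balls $B_n$, put
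$h(G,S)=\lim\frac1n\log\#B_n=\inf\frac1n\log\#B_n$. The growth rate is
$e^{h(G,S)}$, and the algebraic entropy of $G$ is $h(G)=\inf_Sh(G,S)$. When $S$
consists of three involutions, $0\le h(G,S)\le\log2$. No part of this interval is
excluded.

\begin{thm}\label{thm:main}
For every $n$ and every nonempty open interval $I\subset(0,\log2)$, there is a
group $G$ generated by a set $S$ of three involutions, such that $h(G,S)\in I$
and all elements of the $n$-ball have finite order. It has a metabelian normal
subgroup of $2$-power index, and can be chosen of either of the following kinds:

(i) polycyclic and not virtually nilpotent;

(ii) solvable and not polycyclic.
\end{thm}

Letting $n$ tend to infinity, we can attain each value exactly.

\begin{thm}\label{thm:exact}
For every $t\in[0,\log2)$, there is an infinite, amenable, residually finite
$2$-group $G$, generated by a set $S$ of three involutions, with $h(G,S)=t$.
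\end{thm}

\begin{rem}~\begin{enumerate}
\item Solvable groups of exponential growth have $h(G)>0$ by a theorem of
Osin~\cite{Os}. So the case $I=(0,\varepsilon)$ of Theorem~\ref{thm:main} gives
back Proposition~1(ii), (iii) and Proposition~3 of~\cite{BC}. The virtually
abelian groups of~\cite{BC} supply the endpoint~$0$.

\item We prove both theorems for quotients of a class of groups $\Gamma$ that
contains the free groups $F_m$, with any generating set $S$ and with
$h(\Gamma,S)$ in place of $\log 2$. In particular, \emph{the growth rates of
groups with $m$ given generators fill the whole interval $[1,2m-1]$}.

\item That set of growth rates was studied by Grigorchuk and de la
Harpe~\cite{GH}, who showed that it accumulates at $1$. Erschler~\cite{E} proved
that it has the cardinality of the continuum. Arzhantseva, Guba and
Guyot~\cite{AGG} showed that growth rates of amenable groups approach $2m-1$. We
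know of no earlier proof that the set is dense in some interval. By contrast, the
growth rates of a fixed hyperbolic group form a well-ordered set~\cite{FS}.

\item The polycyclic groups of Theorem~\ref{thm:main} are linear, but their
degree must tend to infinity with $n$, by Breuillard's uniform version of the
Burnside--Schur theorem~\cite{Br}.
\end{enumerate}
\end{rem}

It is harder to prescribe $h(G)$, because a lower bound must hold for all
generating sets at once. We can do so if we give up solvability and torsion.

\begin{thm}\label{thm:inf}
For every $m\ge2$ and every nonempty open interval $I\subset(0,\log(2m-1))$,
there is an $m$-generated subgroup $G$ of some $\mathrm{GL}_d(\Z)$ with
$h(G)\in I$.
\end{thm}

We do not know whether $G$ can be taken polycyclic in Theorem~\ref{thm:inf}, nor
whether every positive number is of the form $h(G)$. Our construction also gives
no bound on the derived length in Theorem~\ref{thm:main}.

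The three theorems come from an intermediate value argument. We find finitely
many quotients of $\Gamma$, each with small entropy and a large ball of torsion
elements, whose subdirect product has almost the entropy of $\Gamma$. Then we add
the factors one at a time. As in~\cite{GH,BC}, small entropy and torsion come
from the Grigorchuk group; we place its approximations in permutational wreath
products, in the spirit of~\cite{BE}. The lower bound uses the idea,
from~\cite{AGG}, of recovering a simple path from the set of its edges.

We first fix some notation. If $G_1,G_2$ are quotients of $\Gamma$, let
$G_1\vee G_2$ be the image of $\Gamma$ in $G_1\times G_2$. We keep the letter $S$
for the images of $S$. Counting elements in balls gives
\begin{equation}\label{e:sub}
h(G_1,S)\le h(G_1\vee G_2,S)\le h(G_1,S)+h(G_2,S).
\end{equation}
We call $\Gamma/N$ the \emph{limit} of the groups $\Gamma/N_j$ if the $N_j$
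increase and have union $N$. A ball of given radius in $\Gamma/N_j$ then maps
bijectively to that of $\Gamma/N$ for large $j$. As entropy is an infimum over
radii, $h(\Gamma/N_j,S)$ decreases to $h(\Gamma/N,S)$. If the $n$-ball of
$\Gamma/N$ consists of torsion elements, so does that of $\Gamma/N_j$ for
large~$j$.

A subgroup of $G$ is \emph{$2$-open} if it contains a normal subgroup of $G$ of
$2$-power index. This relation is transitive, and is preserved by finite
intersections and inverse images. Put $G^{[0]}=G$, and let $G^{[j+1]}$ be
generated by the squares in $G^{[j]}$. If $G$ is finitely generated, these
subgroups are $2$-open, and every $2$-open subgroup contains one of them.

For a group $A$, let $\CC(A)$ be the class of finitely generated groups having a
$2$-open subgroup that embeds in a finite direct power of $A$. It is closed under
finitely generated subgroups, finite direct products, and wreath products
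$K\mapsto K^X\rtimes P$, where $P$ is a $2$-group of permutations of a finite set
$X$. Put $\CC=\CC(F_2)$. Groups in $\CC$ are residually finite-$2$ and linear
over $\Z$. The class $\CC$ contains $F_m$ and $\Z/2*\Z/2*\Z/2$, and
$\CC(A)\subset\CC$ whenever $A\in\CC$.

Call a pair $(\beta,\tau)$ of elements of a group \emph{free} if $\beta^2=1$ and,
for each $p$, the $2^p$ products $\beta^{e_1}\tau\cdots\beta^{e_p}\tau$ with
$e_j\in\{0,1\}$ are distinct. We use three groups generated by a free pair. The
first two are $\Z/2*\Z$ and the lamplighter group $\Z/2\wr\Z$, with their
standard generators. The third is the group $A_{\rm pol}$ generated by the maps
$\beta(x)=-x$ and $\tau(x)=\mu x+1$ of $\Z[\sqrt3]$, where $\mu=2+\sqrt3$. It is
metabelian, and polycyclic since $\mu$ is a unit. The pair is free because the
product above sends $0$ to $\sum_{j=1}^p(-1)^{e_1+\dots+e_j}\mu^{j-1}$, and
$\mu>2$.

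Let $\Delta=\langle a,b,c,d\mid a^2=b^2=c^2=d^2=bcd=1\rangle$, which is the free
product $\Z/2*(\Z/2)^2$. Lengths in $\Delta$ and in its quotients refer to
$S_\Delta=\{a,b,c,d\}$. The following lemma is a variant of the construction
in~\cite{BC}. What matters later is that $f$ has length one, however long $u$ may
be.

\begin{lem}\label{lem:slow}
Let $A$ be generated by a free pair $(\beta,\tau)$. For all $n$ and
$\varepsilon>0$, there is a quotient $K\in\CC(A)$ of $\Delta$ such that
$h(K,S_\Delta)<\varepsilon$, the $n$-ball of $K$ consists of torsion elements,
and some pair $(f,u)\in\{b,c,d\}\times\Delta$ is free in $K$.
\end{lem}

\begin{proof}
Consider the homomorphism $\Delta\to\Delta^{\{0,1\}}\rtimes\Z/2$ that sends $a$
to the flip and $b,c,d$ to $(a,c),(a,d),(1,b)$. Its $i$th iterate is a
homomorphism $\Psi_i:\Delta\to\Delta^{\{0,1\}^i}\rtimes P_i$, with $P_i$ a finite
$2$-group. The limit of the groups $\Delta/\ker\Psi_i$ is the first Grigorchuk
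group (see~\cite{GH} and~\cite[Chapter~VIII]{H}). That group is
torsion~\cite{G1} and has subexponential growth~\cite{G2}. So we can fix $i$ such
that every quotient of $\Delta/\ker\Psi_i$ has the first two properties.

Let $J$ be the stabilizer of $1\cdots1\in\{0,1\}^i$, and let $\sigma:J\to\Delta$
be the corresponding coordinate of $\Psi_i$. When $i=1$, it sends $aba,b,c,d$ to
$a,c,d,b$. By induction, $\sigma$ is onto and permutes $b,c,d$ for every $i$.
Choose $f\in\{b,c,d\}$ with $\sigma(f)=b$.

The normal closure $\Delta_0$ of $b$ has index $4$ in $\Delta$. By Kurosh's
theorem, $\Delta_0\cong\langle b\rangle*\langle aba\rangle*\Z$. Hence $\Delta_0$
maps onto $A$ with $b\mapsto\beta$. Composing with $\sigma$, we get an
epimorphism $\theta$ from the $2$-open subgroup $\sigma^{-1}(\Delta_0)$ to $A$,
with $\theta(f)=\beta$. Choose $u$ with $\theta(u)=\tau$, and put
\begin{equation}\label{e:K}
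K=\Delta\Big/\bigcap_{g\in\Delta}g(\ker\theta)g^{-1}.
\end{equation}
There are finitely many distinct conjugates here, and $K\in\CC(A)$. Since
$\ker\Psi_i\subset\ker\theta$, the group $K$ is a quotient of
$\Delta/\ker\Psi_i$. Elements with distinct images under $\theta$ are distinct in
$K$, so $(f,u)$ is free in $K$.
\end{proof}

By a \emph{cocycle} on a group $\Gamma$ we mean a map
$\omega:X\times\Gamma\to\Delta$ with $\omega(x,gg')=\omega(x,g)\omega(xg,g')$,
where $X$ is a finite set on which $\Gamma$ acts on the right through a $2$-group
$P$. Its \emph{weight} is $\max_{s\in S}\sum_{x\in X}|\omega(x,s)|$. For each
quotient $K$ of $\Delta$, it defines a homomorphism $\Gamma\to K^X\rtimes P$,
whose image we denote by $\Gamma(\omega,K)$. The next estimates do not depend on
the size of $X$.

\begin{lem}\label{lem:cocycle}
If $\omega$ has weight at most $\kappa$, then
$h(\Gamma(\omega,K),S)\le\kappa\,h(K,S_\Delta)$. If moreover the $\kappa n$-ball
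of $K$ consists of torsion elements, so does the $n$-ball of $\Gamma(\omega,K)$.
\end{lem}

\begin{proof}
The cocycle identity gives $\sum_x|\omega(x,g)|\le\kappa|g|$. Let
$h'>h(K,S_\Delta)$, so that the $r$-ball of $K$ has at most $Ce^{h'r}$ elements
for all $r$. Summing over the possible lengths of the coordinates, we see that
the $r$-ball of $\Gamma(\omega,K)$ has at most
$\#P\cdot(C(\kappa r+1))^{\#X}e^{h'\kappa r}$ elements. This proves the first
claim.

Let $|g|\le n$, and let $x$ lie on a cycle of $g$ of length $p$. Then
$\omega(x,g^p)=\prod_{j=0}^{p-1}\omega(xg^j,g)$ has length at most $\kappa n$, so
it has finite order in $K$. As this holds for every $x$, the image of $g$ has
finite order.
\end{proof}

The main step shows that such quotients, taken together, retain nearly all the
entropy. The constant $\kappa$ is chosen before $K$.

\begin{prop}\label{prop:key}
Let $\Gamma\in\CC$ be generated by a finite symmetric set $S$. There is an
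integer $\kappa$ with the following property. Let $0\le t<h(\Gamma,S)$, and let
$K$ be a quotient of $\Delta$ in which some $(f,u)\in\{b,c,d\}\times\Delta$ is
free. Then there are cocycles $\omega_1,\dots,\omega_r$ on $\Gamma$, of weight at
most $\kappa$, such that
\[h\big(\Gamma(\omega_1,K)\vee\dots\vee\Gamma(\omega_r,K),S\big)>t.\]
\end{prop}

It rests on the following lemma, proved in the appendix. The lemma says that,
after a few insertions, almost all of a long word can be read off from cocycles
of weight~$4$.

\begin{lem}\label{lem:record}
Let $K,f,u$ be as in Proposition~\ref{prop:key}. Let $\Phi$ be a nonabelian free
group with a finite basis, $N\ne1$ a normal subgroup, and $\varphi:\Phi\to\Z$ a
homomorphism. Let $W$ be a finite set of words of equal length, all of whose
concatenations are reduced, and on which $\varphi$ is constant and nonzero. Then
there are a finite set $Z\subset N$ and a constant $C$ such that the following
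holds for every sufficiently large power $T$ of $2$.

There are finitely many cocycles $\omega_e:Y\times\Phi\to\Delta$ of weight at
most $4$, and a point $o\in Y$, with this property. For every positive multiple
$M$ of $T$, there are a set $E\subset\{1,\dots,M\}$ with $\#E\le CM/T$ and a map
\[W^M\to\Phi,\qquad w=(w_1,\dots,w_M)\mapsto\hat w=z_0w_1z_1\cdots w_Mz_M,\]
in which the $z_j$ lie in $Z$ and at most $CM/T$ of them are nontrivial, such
that $w$ is determined by $(w_j)_{j\in E}$ and the images in $K$ of the elements
$\omega_e(o,\hat w)$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Embed a $2$-open subgroup $\Gamma_0$ in a product
$\Phi_1\times\dots\times\Phi_k$ of free groups of finite rank, with projections
$\pi_i$. A factor meeting $\Gamma_0$ trivially can be deleted, so assume that
each $N_i=\Gamma_0\cap\Phi_i$ contains some $y_i\ne1$. Let $\Phi_i'$ be the last
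of the subgroups $\Phi_i^{[j]}$ that contains $y_i$. Then $y_i$ is nontrivial in
the abelianization of $\Phi_i'$. Replace $\Gamma_0$ by
$\Gamma_0\cap\prod\Phi_i'$, and then $\Phi_i$ by $\pi_i(\Gamma_0)$. Now $N_i$ is
normal in $\Phi_i$, and there is $\varphi_i:\Phi_i\to\Z$ with
$\varphi_i(y_i)\neq0$. Fix a basis of each $\Phi_i$.

Let $X=\Gamma_0\backslash\Gamma$. Choose coset representatives $g_x$, with $1$
representing $\Gamma_0$, and put $\alpha(x,g)=g_xgg_{xg}^{-1}\in\Gamma_0$. A
cocycle $\omega:Y\times\Phi_i\to\Delta$ induces a cocycle $\tilde\omega$ on
$\Gamma$, over the set $X\times Y$, by
\[(x,y)g=\big(xg,\;y\,\pi_i\alpha(x,g)\big),\qquad
\tilde\omega\big((x,y),g\big)=\omega\big(y,\pi_i\alpha(x,g)\big).\]
If $\omega$ has weight at most $4$, then $\tilde\omega$ has weight at most
\[\kappa=4\max_{i}\max_{s\in S}\sum_{x\in X}|\pi_i\alpha(x,s)|.\]
For $g\in\Gamma_0$ we have $\tilde\omega((\Gamma_0,y),g)=\omega(y,\pi_i(g))$.

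We next construct a set to which Lemma~\ref{lem:record} applies. Write
$h=h(\Gamma,S)$. The set $B_\ell\cap\Gamma_0$ has at least $e^{h\ell-O(1)}$
elements, and their coordinates have length $O(\ell)$. So it has a subset $V$ of
size at least $e^{h\ell-O(\log\ell)}$ such that, for each $i$, the length, the
first and last letters, and the $\varphi_i$-value of $\pi_i(v)$ do not depend on
$v\in V$. Call $i$ \emph{active} if $\pi_i$ is not constant on $V$. The active
coordinates separate the elements of $V$. If $i$ is active, then $\Phi_i$ is
nonabelian and the words $\pi_i(v)$ are nonempty.

For active $i$, choose a letter $x$ that differs from the first letter of these
words and from the inverse of their last letter. Choose a conjugate $y_i'$ of
$y_i^{\pm1}$, of length $O(1)$, whose reduced form begins with $x$ and ends with
$x^{-1}$. Choose the sign so that $\varphi_i(\pi_i(v)y_i')\ne0$. Put
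$W=V\prod_iy_i'$, the product being over the active $i$. Then each active
$\pi_i(W)$ satisfies the hypotheses of Lemma~\ref{lem:record}, and
$W\subset B_{\ell'}$ with $\ell'=\ell+O(1)$. Fix $\ell$ so large that
$\log\#W>t\ell'$.

Apply the lemma to $(\Phi_i,N_i,\varphi_i,\pi_i(W))$ for all active $i$, with a
common $T$. Let $\omega_1,\dots,\omega_r$ be the induced cocycles on $\Gamma$,
and let $G=\bigvee_j\Gamma(\omega_j,K)$. Given $w\in W^M$, make in the product
$w_1\cdots w_M$ the insertions prescribed for all the active coordinates. Those
for the coordinate $i$ lie in $N_i$, so they do not affect the other coordinates.
We obtain an element of $\Gamma_0$ of $S$-length at most $(\ell'+C'/T)M$, where
$C'$ depends on neither $T$ nor $M$. Its image in $G$ determines $w$, once the
$w_j$ are known on a fixed set of at most $C'M/T$ indices. Letting $M\to\infty$,
we get
\[h(G,S)\ge\frac{(1-C'/T)\log\#W}{\ell'+C'/T},\]
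and this exceeds $t$ for large $T$.
\end{proof}

\begin{prop}\label{prop:general}
Let $\Gamma\in\CC$ be generated by a finite symmetric set $S$, let $P$ be a
finite $2$-group quotient of $\Gamma$, and let $A$ be generated by a free pair.
For all $n$, $\varepsilon>0$ and $0\le t<h(\Gamma,S)$, the map $\Gamma\to P$
factors through a quotient $G\in\CC(A)$ whose $n$-ball consists of torsion
elements and which satisfies $t<h(G,S)<t+\varepsilon$.
\end{prop}

\begin{proof}
Take $\kappa$ from Proposition~\ref{prop:key}, then $K$ from Lemma~\ref{lem:slow}
applied to $\kappa n$ and $\varepsilon/\kappa$, and then the cocycles
$\omega_1,\dots,\omega_r$. For $0\le j\le r$, put
\begin{equation}\label{e:G}
G_j=P\vee\Gamma(\omega_1,K)\vee\dots\vee\Gamma(\omega_j,K)\in\CC(A).
\end{equation}
By Lemma~\ref{lem:cocycle} and~\eqref{e:sub}, the $n$-ball of $G_j$ consists of
torsion elements, and $h(G_j,S)<h(G_{j-1},S)+\varepsilon$. Also
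$h(G_0,S)=0\le t<h(G_r,S)$. Take for $G$ the first $G_j$ with $h(G_j,S)>t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:general} to $\Gamma=\Z/2*\Z/2*\Z/2$, for which
$h(\Gamma,S)=\log2$, with $(t,t+\varepsilon)\subset I$. Take $P=(\Z/2)^3$, so
that the generators remain distinct involutions. The group $G$ has exponential
growth, so it is not virtually nilpotent. The choice $A=A_{\rm pol}$ gives~(i).
The choice $A=\Z/2\wr\Z$ gives~(ii), since a polycyclic subgroup of a finite
power of this group is finite-by-abelian, and so has polynomial growth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We first modify Proposition~\ref{prop:general} so that it can be iterated. The
group $A=\Z/2\wr\Z$ is the limit of the groups
\[A_R=\langle\beta,\tau\mid\beta^2=1,\ [\beta,\tau^j\beta\tau^{-j}]=1
\text{ for }1\le j\le R\rangle.\]
Each $A_R$ is an HNN extension of $(\Z/2)^{R+1}$. If $2^k>R$, the map
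$A_R\to\Z/2\wr\Z/2^k$ is injective on that subgroup, so its kernel is free. Thus
$A_R\in\CC$.

In the proof of Lemma~\ref{lem:slow}, take the map $\Delta_0\to A$ to factor
through $\Z/2*\Z$. Replacing $A$ by $A_R$ in~\eqref{e:K} gives groups $K_R\in\CC$
with limit $K$. Replacing $K$ by $K_R$ in~\eqref{e:G}, with the same cocycles,
shows that the solvable group $G$ of Proposition~\ref{prop:general} is a limit of
quotients of $\Gamma$ that lie in $\CC$. One of these, say $G'$, therefore has
the following properties:
\begin{itemize}
\item $\Gamma\to P$ factors through $G'$, and $t<h(G',S)<t+\varepsilon$;
\item the $n$-ball of $G'$ consists of torsion elements;
\item some nonempty finite $\Omega\subset G'$ has
$\#(\Omega s\triangle\Omega)<\varepsilon\#\Omega$ for all $s\in S$.
\end{itemize}

Now let $\Gamma_0\in\CC$ and $0\le t<h(\Gamma_0,S)$. We define successive
quotients $\Gamma_n\in\CC$ with $h(\Gamma_n,S)>t$, and finite $2$-group quotients
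$P_n$ of $\Gamma_n$, starting with $P_0=1$. Choose a finite $2$-group quotient
$P_n$ of $\Gamma_{n-1}$, through which the map to $P_{n-1}$ factors, and into
which the $n$-ball of $\Gamma_{n-1}$ injects. Let $\Gamma_n$ be the group $G'$
obtained from $\Gamma_{n-1}$, $P_n$, $n$ and $\varepsilon=1/n$.

The limit $G$ of the $\Gamma_n$ is a torsion group with $h(G,S)=t$. It is
infinite, since all the $\Gamma_n$ are. It maps onto every $P_n$, injectively on
its $n$-ball, so it is a residually finite $2$-group. The uniform measures on the
sets $\Omega$ push forward to almost invariant probability measures on $G$, so
$G$ is amenable. The theorem is the case $\Gamma_0=\Z/2*\Z/2*\Z/2$.
\end{proof}

For Theorem~\ref{thm:inf} we need lower bounds on entropy that survive a change
of generators. Let $S$ be the standard symmetric generating set of $F_m$. For a
homomorphism $\rho$ defined on $F_m$, write $h(\rho)=h(\rho(F_m),\rho(S))$. The
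next lemma is also proved in the appendix.

\begin{lem}\label{lem:lsc}
Let $\Pi\in\CC$, and let $\rho:F_m\to\Pi$ satisfy $h(\rho)>t$. There is a
$2$-open normal subgroup $U$ of $\Pi$ such that $h(\rho')>t$ for every
homomorphism $\rho':F_m\to\Pi$ that agrees with $\rho$ modulo $U$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Let $(t,t+2\varepsilon)\subset I$. Apply Proposition~\ref{prop:key} and
Lemmas~\ref{lem:slow} and~\ref{lem:cocycle}, with $A=\Z/2*\Z$. They give
epimorphisms $\rho_j:F_m\to G_j$ for $1\le j\le r$, with $G_j\in\CC$ and
$h(\rho_j)<\varepsilon$, whose product has entropy greater than $t+\varepsilon$.
Lemma~\ref{lem:lsc}, applied to this product and to $t+\varepsilon$, gives a
subgroup $U$ of $\prod G_j$.

Let $p:F_m\to P=F_m/F_m^{[k]}$ be the quotient map, where $k\ge1$ is so large
that each map $F_m\to G_j/(U\cap G_j)$ factors through $p$. Replace $G_j$ by
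$G_j\vee P$, which changes no entropy, and let $p_j:G_j\to P$ be the projection.
By the choice of $U$:
\begin{itemize}
\item[($*$)] if homomorphisms $\rho'_j:F_m\to G_j$ satisfy $p_j\rho'_j=p$ for all
$j$, then their product has entropy greater than $t+\varepsilon$.
\end{itemize}
Since $F_m^{[k]}$ is a verbal subgroup, every epimorphism $F_m\to P$ has the form
$\alpha p$ with $\alpha\in\mathrm{Aut}(P)$. By the Burnside basis theorem, every
generating set of $P$ contains $m$ elements that generate $P$.

For $J\subset\mathrm{Aut}(P)\times\{1,\dots,r\}$, form the fibre product
\[G_J=\Big\{\big(x,(g_{\alpha,j})\big)\in P\times\prod_{(\alpha,j)\in J}G_j\ :\
\alpha p_j(g_{\alpha,j})=x\text{ for all }(\alpha,j)\in J\Big\}.\]
Call a homomorphism $F_m\to G_J$ \emph{admissible} if its composite with
$G_J\to P$ is onto. Let $h_J$ be the infimum of the entropies of admissible
homomorphisms. Thus $h_\emptyset=0$.

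Suppose that $h_J\le t$. Choose an admissible $\rho$ with
$h(\rho)<t+\varepsilon$, and write its composite with $G_J\to P$ as $\alpha p$.
By ($*$), some pair $(\alpha,j)$ is missing from $J$. Adjoin it to get $J'$. Then
$(\rho,\rho_j)$ is admissible for $J'$, so $h_{J'}<t+2\varepsilon$. There are
only finitely many pairs. So, starting from $\emptyset$, we reach a set $J$ with
$t<h_J<t+2\varepsilon$.

Let $G\in\CC$ be the image of an admissible homomorphism to $G_J$ of entropy less
than $t+2\varepsilon$. Then $h(G)<t+2\varepsilon$. As $G$ maps onto $P$, every
generating set of $G$ contains $m$ elements that define an admissible
homomorphism. Hence $h(G)\ge h_J>t$.
\end{proof}

\appendix

\section*{Appendix}

It remains to prove Lemmas~\ref{lem:record} and~\ref{lem:lsc}. The two proofs are
independent of each other.

\begin{proof}[Proof of Lemma~\ref{lem:record}]
We may assume that $\varphi$ is onto, and that its value $\eta$ on $W$ is
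positive. Since $\Phi$ has trivial centre, there is an element $y\ne1$ in
$[N,\Phi]\subset N\cap\ker\varphi$.

\smallskip\noindent\emph{Simple paths.}
The subwords of concatenations of words of $W$ on which $\varphi$ vanishes have
bounded length. Choose a finite $2$-group quotient $P$ of $\Phi$ in which $y$ and
all the nonempty such subwords are nontrivial. Let $Q$ be the image of $\Phi$ in
$P\times\Z$, and let $\YY$ be its Cayley graph, with an edge from $q$ to $qs$ for
each $q\in Q$ and each basis element $s$. We call the $\Z$-coordinate of a vertex
its \emph{height}. By the choice of $P$, for every $w\in W^M$ the path that
starts at $1$ and spells $w_1\cdots w_M$ has no repeated vertex.

\smallskip\noindent\emph{Three marked edges.}
Let $R=\ker(\Phi\to Q)=\pi_1(\YY)$, and let $k$ be the order of $y$ in $Q$; it is
even. The group $R\langle y\rangle$ is free. So its map to
$R\langle y\rangle/R=\Z/k$, which sends $y$ to $1$, lifts to a homomorphism
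$\chi$ to $\Z$. Then $\chi/k$ is a homomorphism $R\to\Z$ that takes the odd value
$\chi(y)$ at $y^k$. Hence the loop spelling $y^k$ is nonzero in
$H_1(\YY;\Z/2)$, and crosses some edge an odd number of times.

Take three disjoint translates of this loop, and such edges $e_a,e_b,e_c$ on
them. Mark these edges with the involutions $a,b,c\in\Delta$. The \emph{value} of
a path is the product of the marks that it meets, in order. The ends of each
marked edge are joined by unmarked edges of its own loop, so the unmarked edges
connect $\YY$. Therefore, at any vertex $q$, each of $a,b,c$ is the value of a
loop spelling a conjugate of $y^k$. It follows that for every $g\in\Delta$ there
is $z(q,g)\in N$ that spells a loop at $q$ with value $g$. Let $Z$ consist of $1$
and the finitely many elements
\[z(q,g_1^{-1}ug_2^{-1}),\qquad q\text{ of height in }[0,\eta),\quad
|g_1|,|g_2|\le3.\]
Let $r_1$ bound the absolute value of $\varphi$ on the prefixes of words of $W$,
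and that of the heights of the ends of the marked edges. Let $r_2$ bound the
absolute value of $\varphi$ on the prefixes of words of $Z$. Put
$B=3r_1+2r_2+1$. Nothing so far depends on $T$.

\smallskip\noindent\emph{The cocycles.}
Let $T>2B$ be a power of $2$ divisible by $\#P$. Then $\zeta=(1,T)$ is a central
element of $Q$, and $Y=Q/\langle\zeta\rangle$ is a finite $2$-group with Cayley
graph $\YY/\langle\zeta\rangle$. Let $o$ be its identity. Call an edge of $\YY$
\emph{inner} if both its ends have height in $[B,T-B]$. For each inner edge $e$,
mark the images of $e_a,e_b,e_c,e$ in $\YY/\langle\zeta\rangle$ with $a,b,c,f$.
Let $\omega_e(x,g)$ be the value of the path that starts at $x\in Y$ and spells
$g$. This is a cocycle of weight at most~$4$.

\smallskip\noindent\emph{The insertions.}
Let $w\in W^M$ and put $\nu=M\eta/T$. For $0\le p\le\nu$, let
$j_p=\lceil pT/\eta\rceil$. After $j_p$ factors, the path of $w$ is at a vertex
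$\zeta^pq$, with $q$ of height in $[0,\eta)$. Consider its crossings of the edges
$\zeta^pe_a,\zeta^pe_b,\zeta^pe_c$. Let $g_1$ and $g_2$ be the products of the
corresponding marks met before and after that moment. The path is simple, so
$|g_1|,|g_2|\le3$. Put $z_{j_p}=z(q,g_1^{-1}ug_2^{-1})$, and let all other $z_j$
be trivial.

The loop inserted at $j_p$ stays within $r_1+r_2$ of the height $pT$. So it meets
no $\langle\zeta\rangle$-translate of an inner edge, and no
$\langle\zeta\rangle$-translates of $e_a,e_b,e_c$ except those by $\zeta^p$.
Along the path of $\hat w$, the marks of the latter three edges thus multiply to
$u$. The height on this path stays in $[-r_1-r_2,\nu T+r_1+r_2]$, and never falls
more than $2r_1+2r_2$ below an earlier value. Hence a crossing of $\zeta^pe$,
with $e$ inner, comes after all crossings of $\zeta^pe_a,\zeta^pe_b,\zeta^pe_c$,
and before all crossings of their translates by $\zeta$. We conclude that
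\[\omega_e(o,\hat w)=u\,f^{\epsilon_0}u\,f^{\epsilon_1}u\cdots
f^{\epsilon_{\nu-1}}u,\]
where $\epsilon_p=1$ if the path of $w$ contains $\zeta^pe$, and $\epsilon_p=0$
otherwise. As $(f,u)$ is free in $K$, the image of this element in $K$ determines
all the $\epsilon_p$.

\smallskip\noindent\emph{Recovering $w$.}
Let $E$ be the set of those $j\in\{1,\dots,M\}$ for which $(j-1)\eta$ is within
$B+r_1$ of a multiple of $T$. Both $\#E$ and the number $\nu+1$ of insertions are
at most $CM/T$, for a constant $C$ independent of $M$ and $T$. If $j\notin E$,
then every edge traversed by the factor $w_j$ has the form $\zeta^pe$, with $e$
inner and $0\le p<\nu$.

Suppose that $w\ne w'$ agree on $E$ and give the same elements of $K$. Their
paths first part at a vertex $q$, in the course of a factor of index $j\notin E$.
The edge by which $w$ leaves $q$ is some $\zeta^pe$ as above, so it also lies on
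the path of $w'$. It does not belong to the common initial segment, and the path
of $w'$ visits $q$ only once. So $w'$ leaves $q$ by the same edge, a
contradiction.
\end{proof}

The next proof separates the factors of a product by an element of bounded
length, as Fujiwara and Sela~\cite{FS} do in a single hyperbolic space.

\begin{proof}[Proof of Lemma~\ref{lem:lsc}]
Embed a $2$-open normal subgroup $\Pi_0$ of $\Pi$ in $(F_2)^k$. Let $\Sigma$ be a
finite symmetric generating set of $H=\rho^{-1}(\Pi_0)$. Let $\rho'$ agree with
$\rho$ modulo $\Pi_0$, and write $\rho_i,\rho'_i:H\to F_2$ for the coordinates.
All implied constants below are independent of $\rho'$ and of the radius $\ell$.

For each $i$ with $\rho'_i$ nontrivial, let $H$ act through $\rho_i'$ on the
Cayley tree of $F_2$. Write $\lambda_i$ for translation length, and put
$D_i=\min_x\max_{s\in\Sigma}d(x,sx)>0$. Suppose that $z\in H$ has length $O(1)$
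and that $\lambda=\lambda_i(z)\ge D_i/2$. Then the axis $L$ of $z$ contains a
point $o$ that each generator moves by $O(\lambda)$. The stabilizer $C_i$ of $L$
in $F_2$ is a cyclic group of translations of $L$. Since $F_2$ acts freely, two
distinct translates of $L$ overlap in length less than~$\lambda$.

\smallskip\noindent\emph{One element $z$ works for all $i$.}
Let $\lambda_*$ be the maximum of $\lambda_i$ on $\Sigma\cup\Sigma^2$. Any two
axes of generators are within $\lambda_*/2$ of each other. By Helly's property,
some point is within $\lambda_*/4$ of all of them, so $D_i\le3\lambda_*/2$. Thus
some $y\in\Sigma\cup\Sigma^2$ has $\lambda_i(y)\ge D_i/2$.

Assume that $z$ works for the indices before $i$, and consider $g=z^Ny^{\pm1}$.
For one of the signs, $\lambda_i(g)\ge\lambda_i(z^N)+\lambda_i(y)\ge D_i/2$: if
the two axes overlap, take the sign for which the directions agree. For $j<i$,
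use the notation $L,o,\lambda$ in the $j$th tree. Whether or not $y$ stabilizes
$L$, we have $d(z^{-N}o,y^{\pm1}z^No)\ge(2N-O(1))\lambda$. Therefore
\[\lambda_j(g)=d(o,g^2o)-d(o,go)\ge(N-O(1))\lambda.\]
So $g$ works for all indices up to $i$, for some $N=O(1)$. By induction, we may
fix $z$ of length $O(1)$ that works for all indices.

\smallskip\noindent\emph{Separating the factors.}
Choose $V\subset H\cap B_\ell$ on which $\rho$ is injective, with
$\#V\ge e^{h(\rho)\ell-O(1)}$. In the $i$th tree, identify $L$ with $\mathbf R$
so that $o=0$ and $z$ is the translation by $\lambda$. If $v\in V$ and
$vL\neq L$, then the projections of $vL$ and $v^{-1}L$ to $L$ have length less
than $\lambda$ and lie within $O(\ell\lambda)$ of $o$. Also
$d(L,vL)=O(\ell\lambda)$. After dividing $\#V$ by at most $O(\ell^{3k})$, we may
thus assume the following in each tree. Either all $v\in V$ stabilize $L$, or
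none does and there are integers $\alpha,\gamma,\delta$ such that, for all
$v\in V$,
\begin{itemize}
\item $vL$ projects into $[\alpha\lambda,(\alpha+2)\lambda]$, and $v^{-1}L$
projects into $[\gamma\lambda,(\gamma+2)\lambda]$;
\item $\delta\lambda\le d(L,vL)\le(\delta+1)\lambda$.
\end{itemize}
Choose $0\le n\le7k$ with $|n+\alpha-\gamma|\ge4$ in all trees of the second
kind. For $v_1,\dots,v_M\in V$, put $g_j=v_1z^nv_2\cdots z^nv_j$.

We claim that $\rho'_i(g_M)$ determines all the cosets $\rho'_i(g_j)C_i$. This is
clear in trees of the first kind, and also when $\rho'_i$ is trivial, in which
case we put $C_i=1$. Otherwise let $L_0=L$ and $L_j=g_jL$. The projections of
$L_{j-1}$ and $L_{j+1}$ to $L_j$ are at least $2\lambda$ apart. By downward
induction on $j<M$, the point $g_Mo$ projects to $L_j$ inside the projection of
$L_{j+1}$. So, for $0<j<M$, the shortest path from $L_{j-1}$ to $g_Mo$ reaches
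$L_j$ after the distance $d(L,v_jL)$, and then follows $L_j$ for at least
$2\lambda$. Its part between the distances $(\delta+1)\lambda$ and
$(\delta+2)\lambda$ lies in $L_j$, and in no other translate of $L$. Hence
$L_{j-1}$ and $g_Mo$ determine $L_j$, which proves the claim.

\smallskip\noindent\emph{Counting.}
Since $F_2$ is residually finite-$2$, there is a $2$-open normal subgroup
$U\subset\Pi_0$ of $\Pi$, depending on $\ell$, with this property: if $\rho'$
agrees with $\rho$ modulo $U$, and $g\in H\cap B_{8\ell}$ has $\rho'_i(g)=1$,
then $\rho_i(g)=1$. Let $\rho'$ be such a homomorphism.

Fix $\rho'(g_M)$ and $v_1,\dots,v_{j-1}$, and let $v$ be one possible value of
$v_j$. As $v'$ runs over the possible values, the elements $\rho_i'(v^{-1}v')$
lie in $C_i$, so they commute. By the choice of $U$, the elements
$\rho_i(v^{-1}v')$ commute too. They lie in a cyclic subgroup of $F_2$ and have
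length $O(\ell)$, so they take $O(\ell)$ values. Since $\rho$ is injective on
$V$, there are $O(\ell^k)$ possibilities for $v_j$. As $g_M$ has length at most
$(\ell+O(1))M$, we obtain
\[h(\rho')\ge\frac{h(\rho)\ell-O(\log\ell)}{\ell+O(1)}.\]
It suffices to fix $\ell$ so that the right-hand side exceeds $t$, and to take
the corresponding~$U$.
\end{proof}

\begin{thebibliography}{AGG}

\bibitem[AGG]{AGG} Goulnara {\sc Arzhantseva}, Victor {\sc Guba}, Luc {\sc Guyot}.
\newblock {\em Growth rates of amenable groups}.
\newblock J. Group Theory {\bf 8}, 389--394 (2005).

\bibitem[BC]{BC} Laurent {\sc Bartholdi}, Yves {\sc de Cornulier}.
\newblock {\em Infinite groups with large balls of torsion elements and small
entropy}. \newblock Arch. Math. (Basel) {\bf 87}, 104--112 (2006).

\bibitem[BE]{BE} Laurent {\sc Bartholdi}, Anna {\sc Erschler}.
\newblock {\em Growth of permutational extensions}.
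\newblock Invent. Math. {\bf 189}, 431--455 (2012).

\bibitem[Br]{Br} Emmanuel {\sc Breuillard}.
\newblock {\em A height gap theorem for finite subsets of
$\mathrm{GL}_d(\overline{\mathbf Q})$ and nonamenable subgroups}.
\newblock Ann. of Math. {\bf 174}, 1057--1110 (2011).

\bibitem[E]{E} Anna {\sc Erschler}.
\newblock {\em Growth rates of small cancellation groups}.
\newblock In ``Random walks and geometry'', de Gruyter, Berlin, 421--430 (2004).

\bibitem[FS]{FS} Koji {\sc Fujiwara}, Zlil {\sc Sela}.
\newblock {\em The rates of growth in a hyperbolic group}.
\newblock Invent. Math. {\bf 233}, 1427--1470 (2023).

\bibitem[G1]{G1} Rostislav I. {\sc Grigorchuk}.
\newblock {\em On the Burnside problem for periodic groups}.
\newblock Funct. Anal. Appl. {\bf 14}, 41--43 (1980).

\bibitem[G2]{G2} Rostislav I. {\sc Grigorchuk}.
\newblock {\em Degrees of growth of finitely generated groups, and the theory of
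invariant means}. \newblock Math. USSR Izv. {\bf 25}, 259--300 (1985).

\bibitem[GH]{GH} Rostislav I. {\sc Grigorchuk}, Pierre {\sc de la Harpe}.
\newblock {\em Limit behaviour of exponential growth rates for finitely generated
groups}. \newblock Monogr. Enseign. Math. {\bf 38}, 351--370 (2001).

\bibitem[H]{H} Pierre {\sc de la Harpe}.
\newblock ``Topics in geometric group theory''.
\newblock University of Chicago Press, Chicago, IL, 2000.

\bibitem[Os]{Os} Denis V. {\sc Osin}.
\newblock {\em The entropy of solvable groups}.
\newblock Ergodic Theory Dynam. Systems {\bf 23}, 907--918 (2003).

\end{thebibliography}
\end{document}
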